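\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,mathrsfs,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bU}{\underline{U}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\mbi}{\mathbf{i}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\renewcommand{\Re}{\operatorname{Re}}
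\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\title[Multidimensional Riemann shocks]{Stability of multidimensional Riemann shocks\\ of hyperbolic systems of balance laws\\ under nonlocalized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For uniformly stable plane Riemann shocks of hyperbolic systems of balance laws, in any space dimension and of any Lax type, we prove that diffusive spectral stability implies nonlinear stability. Perturbations need not be localized, and the initial front may be unbounded. The decay is measured by the oscillation of the initial front at the diffusive scale, and this identifies exactly which small perturbations die out. On cylinders, we obtain exponential decay at any rate smaller than the spectral gap. The main ingredients are Kreiss symmetrizers that detect the damping due to the source term, and a doubling of variables argument for the front, carried out in the absence of a comparison principle.
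\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overall motivation}

A Riemann shock of a system of balance laws is a traveling wave made of two equilibria separated by a jump. Faye and Rodrigues \cite{FR} proved that, in one space dimension, such a wave is nonlinearly orbitally stable as soon as it is spectrally stable with a gap. Among the extensions they call for is the stability of these shocks as plane waves of multidimensional systems. We provide this extension here.

In one dimension, the large-time stability of discontinuous waves is also understood for scalar laws \cite{DR1,DR2}, for hydraulic shocks \cite{YZ1} and, recently, for general relaxation profiles with a subshock \cite{ABYZ,Ba}. Much less is known in several dimensions. The theory of Majda \cite{Ma1,Ma2} is local in time. Plane Riemann shocks of scalar laws are treated in \cite{DR1}, the spectral stability of plane hydraulic shocks in \cite{YZ2}, and smooth relaxation profiles in \cite{KZ}. In \cite{Zu}, Zumbrun proposes to derive multidimensional damping estimates for relaxation shocks from Kreiss symmetrizers. We are not aware of a result in the literature that deduces large-time nonlinear stability from spectral assumptions for discontinuous waves of multidimensional systems.

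The choice of perturbations matters. Those of \cite{FR}, seen in several dimensions, do not decay along the front, so that uniformly local spaces are the natural setting. There is then no spectral gap, and the front formally obeys a viscous Hamilton--Jacobi equation. Its nonlinearity is critical for bounded fronts and supercritical for Lipschitz ones. For reaction-diffusion systems, the critical case was recently solved by de Rijk and van Winden \cite{dRvW} for plane fronts, and by Alexopoulos and de Rijk \cite{AdR} for large bounded modulations of wave trains. We treat all fronts of small slope, with no isotropy or convexity assumption.

\subsection{Main statement}

We consider
\begin{equation}\label{edp}
\partial_tU+\partial_x(A(U))+\sum_{j=1}^{d-1}\partial_{y_j}(F_j(U))=g(U),
\qquad (x,y)\in\R\times\R^{d-1},
\end{equation}
with smooth $A$, $F_j$, $g$, and $U$ valued in $\R^n$. The reference wave is $\bU(x-\sigma t)$, where $\bU=\bU_\pm$ for $\pm x>0$, $g(\bU_\pm)=0$ and $[A(\bU)]_0=\sigma[\bU]_0$. Here $[W]_0=W|_{x=0^+}-W|_{x=0^-}$.

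Throughout, $X=(t,y)\in\R^d$, and $\nabla=(\partial_0,\dots,\partial_{d-1})$ is the gradient with respect to $X$, time included. We set $F_0(U)=U$ and
\[
\cA(U,q)=A(U)-\sigma U-\sum_{j=0}^{d-1}q_jF_j(U).
\]
The function $(\bU+V)(t,x-\sigma t-\psi(t,y),y)$, with $V$ smooth on either side of $x=0$, is a weak solution to \eqref{edp} if and only if
\begin{equation}\label{syst}
\left\{\begin{aligned}
\sum_{j=0}^{d-1}D_UF_j(\bU+V)\partial_jV+D_U\cA(\bU+V,\nabla\psi)\partial_xV&=g(\bU+V),\qquad x\neq0,\\
[\cA(\bU+V,\nabla\psi)]_0&=0.
\end{aligned}\right.
\end{equation}

Let $\A_\pm=D_UA(\bU_\pm)-\sigma I_n$, $\F_\pm(\eta)=\sum_{j\geq1}\eta_jD_UF_j(\bU_\pm)$ and $\G_\pm=D_Ug(\bU_\pm)$. For $(\lambda,\eta)\in\C\times\R^{d-1}$, the symbol of the linearized jump condition is
\[
\B(\lambda,\eta)(w,W_+,W_-)=w\Big(\lambda[\bU]_0+\mbi\sum_{j\geq1}\eta_j[F_j(\bU)]_0\Big)-\A_+W_++\A_-W_-.
\]
We denote by $\E_\pm(\lambda,\eta)$ the stable space of $\pm\A_\pm^{-1}(\G_\pm-\lambda-\mbi\F_\pm(\eta))$. For $\Re\lambda>0$, we denote by $\E_\pm^\infty(\lambda,\eta)$ the same space with $\G_\pm$ replaced by $0$.

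Our structural assumptions are those of the short-time theory.
\begin{itemize}
\item[(H1)] Near $\bU_\pm$, the system is Friedrichs symmetrizable and its characteristic speeds have constant multiplicities. The matrices $\A_\pm$ are invertible.
\end{itemize}
Then $\E^\infty_\pm$ extend continuously to $\Re\lambda\geq0$, $(\lambda,\eta)\neq0$; see \cite{Kr,Me00,MZ}.
\begin{itemize}
\item[(H2)] The shock is uniformly stable in the sense of Majda: for all such $(\lambda,\eta)$, the map $\B(\lambda,\eta)$ is an isomorphism from $\C\times\E_+^\infty\times\E_-^\infty$ onto $\C^n$.
\end{itemize}
In particular the shock is a Lax shock, which need not be extreme.

Our first spectral assumption concerns the two equilibria.
\begin{itemize}
\item[(S1)] There is $\alpha_0>0$ such that, for all $(\xi,\eta)\in\R^d$, the eigenvalues of $\G_\pm-\mbi\xi\A_\pm-\mbi\F_\pm(\eta)$ have real part at most $-\alpha_0$.
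\end{itemize}
For $\Re\lambda>-\alpha_0$, the spaces $\E_\pm$ are then analytic and have the dimensions of $\E^\infty_\pm$. The Evans--Lopatinski\u{\i} determinant $\Delta(\lambda,\eta)$ is the determinant of $\B(\lambda,\eta)$ on $\C\times\E_+\times\E_-$, in local analytic bases. Translation invariance forces $\Delta(0,0)=0$.
\begin{itemize}
\item[(S2)] $\Delta(\lambda,\eta)\neq0$ when $\Re\lambda\geq0$ and $(\lambda,\eta)\neq0$.
\item[(S3)] $\partial_\lambda\Delta(0,0)\neq0$, and the root $\lambda_*(\eta)$ issued from the origin satisfies $\Re\lambda_*(\eta)\leq-c|\eta|^2$ for some $c>0$ and all small $\eta$.
\end{itemize}
Appendix~\ref{s:example} gives examples, of arbitrary amplitude and in every dimension.

We write $\|V\|_{H^s_\ul}$ for the supremum of the $H^s$ norms of $V$ over unit cubes contained in $\{x\neq0\}$. A pair $(V_0,\psi_0)\in H^s_\ul\times\mathscr C^1(\R^{d-1})$ is \emph{$H^s$-compatible} if there are functions $\psi_1,\dots,\psi_s$ of $y$ such that the jump condition and its first $s-1$ time derivatives hold at $t=0$. In these relations $\partial_t^k\psi$ is replaced with $\psi_k$, and time derivatives of $V$ are computed from the interior equation. When $V_0$ is small, compatibility implies $\|\nabla_y\psi_0\|_{L^\infty}\leq C\|V_0\|_{L^\infty}$. Conversely, any $\psi_0$ whose gradient is small in $H^{s-1/2}_\ul$ belongs to a small compatible pair; see Section~\ref{s:data}. Finally, we set
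\[
\osc(\psi_0;r)=\sup_{|y-y'|\leq r}|\psi_0(y)-\psi_0(y')|.
\]

\begin{thm}\label{th:main}
Let $d\geq2$ and let $s>d/2+1$ be an integer. Assume \textup{(H1)--(H2)} and \textup{(S1)--(S3)}. There exist positive $C_0$ and $\epsilon_0$ such that any $H^s$-compatible $(V_0,\psi_0)$ with $\|V_0\|_{H^s_\ul}\leq\epsilon_0$ generates a global solution to \eqref{syst}, with $V\in L^\infty(\R_+;H^s_\ul)\cap W^{1,\infty}(\R_+;H^{s-1}_\ul)$ and $\psi\in\mathscr C^2$, that satisfies for all $t\geq0$
\begin{equation}\label{main}
\|V(t)\|_{H^s_\ul}+\|\nabla\psi(t)\|_{L^\infty}+\|\nabla^2\psi(t)\|_{L^\infty}
\leq C_0\,\frac{\|V_0\|_{H^s_\ul}+\osc\big(\psi_0;\sqrt{1+t}\,\big)}{\sqrt{1+t}}.
\end{equation}
\end{thm}

The right-hand side is always $\mathcal O(\|V_0\|_{H^s_\ul})$, so that the shock is stable in the sense of Lyapunov. It is $\mathcal O(t^{-1/2})$ when $\psi_0$ is bounded, and $\epsilon_0$ does not depend on the bound. It is $\mathcal O(t^{-(1-\beta)/2})$ when $\osc(\psi_0;r)=\mathcal O(r^\beta)$, $0\leq\beta\leq1$. The estimate also determines the local basin of attraction.

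\begin{cor}\label{cor}
Let $\ell=\lim_{r\to\infty}\osc(\psi_0;r)/r$. The solutions of Theorem~\ref{th:main} satisfy
\[
C^{-1}\ell\leq\inf_{t\geq0}\|V(t)\|_{L^\infty},\qquad
\limsup_{t\to\infty}\|V(t)\|_{H^s_\ul}\leq C_0\,\ell,
\]
with $C$ independent of the data. In particular, $V(t)\to0$ uniformly if and only if $\osc(\psi_0;r)=o(r)$.
\end{cor}

\begin{rmk}
The scale $\sqrt t$ in \eqref{main} is already optimal for the linearized problem. Indeed, the normal mode with front $\Re e^{\lambda_*(\eta)t+\mbi\eta\cdot y}$ has $V_0=\mathcal O(|\eta|)$, and both sides of \eqref{main} are of order $|\eta|$ at time $|\eta|^{-2}$.
\end{rmk}

When $y$ lies in a flat torus $\mathbb T^{d-1}$, a spectral gap becomes possible.

\begin{thm}\label{th:cyl}
Let $d\geq1$, let $s>d/2+1$ be an integer, and consider \eqref{syst} with $y\in\mathbb T^{d-1}$. Assume \textup{(H1)}, \textup{(H2)} and \textup{(S1)}. Assume that the origin is the only zero of $\Delta$ with $\Re\lambda>-\alpha_0$ and $\eta$ in the dual lattice, and that $\partial_\lambda\Delta(0,0)\neq0$. Let $\mathcal X$ be either $H^s$ or $H^s_\ul$.

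For any $0<\alpha<\alpha_0$, there exist positive $C_0$ and $\epsilon_0$ such that any $H^s$-compatible $(V_0,\psi_0)$ with $\|V_0\|_{\mathcal X}\leq\epsilon_0$ generates a global solution that satisfies, for some constant $\psi_\infty$,
\[
\|V(t)\|_{\mathcal X}+\|(\psi-\psi_\infty,\nabla\psi,\nabla^2\psi)(t)\|_{L^\infty}
\leq C_0\,e^{-\alpha t}\|V_0\|_{\mathcal X},\qquad t\geq0.
\]
\end{thm}

The case $d=1$, $\mathcal X=H^2$, with simple characteristic speeds, is the main theorem of \cite{FR}. In that case (H2) is the invertibility of the boundary map at infinite frequency. It is used in \cite[Section~4.1]{FR}, where it is presented as a consequence of spectral stability. We keep it as a separate assumption.

The proof has three stages. First, we show that (S1) allows one to modify Kreiss symmetrizers so that they provide high-frequency damping, glancing frequencies included. This is in the spirit of \cite{Zu}, and extends the use made in \cite{FR} of the compensators of \cite{SK}. The outcome is that $V$ is slaved to the slope of the front.

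Second, we compare the solution with all slightly tilted plane waves. For each tilt, this gives a scalar renewal equation for the front, with a quadratic remainder. Its kernel need not be positive, but its iterates are positive up to exponentially small tails, by the saddle point method of local limit theorems \cite{Ri}.

Third, a Cole--Hopf transform, a familiar tool for nonlocalized perturbations (see for instance \cite{AdR}), turns these equations into mean value inequalities. Here it is used to dominate the quadratic terms rather than to cancel them. The inequalities are accurate enough to run the doubling of variables of Ishii and Lions \cite{IL}, in the form of a reflection coupling \cite{LR,LP}.

\subsection{Outline and perspectives}

We do not treat weakly stable shocks, variable multiplicities, or reference profiles that are not piecewise constant. Note also that (H2) requires $n\geq d$, so that the multidimensional scalar case of \cite{DR1} lies outside our setting.

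Section~\ref{s:lin} contains the linear estimates. Section~\ref{s:red} reduces the nonlinear problem to the front. Section~\ref{s:stab} proves the stated results. The letters $C$ and $c$ denote positive constants that may change from line to line, $t_+=\max(t,0)$, and $\Re M=(M+M^*)/2$ for matrices and operators.

\section{The linearized problem}\label{s:lin}

\subsection{Classical facts}\label{s:facts}

A \emph{coefficient} is a pair $a=(v,q)$, where $v(X,x)\in\R^n$ is Lipschitz on each side of $x=0$ and $q(X)\in\R^d$ is Lipschitz. For $\delta\in[0,1]$, we define $\cL_\delta[a](W,w)=(f,h)$ by
\begin{align*}
f&=\sum_{j=0}^{d-1}D_UF_j(\bU+v)\partial_jW+D_U\cA(\bU+v,q)\partial_xW-\G_\pm W,\qquad \pm x>0,\\
h&=\sum_{j=0}^{d-1}\partial_jw\,[F_j(\bU+v)]_0-[D_U\cA(\bU+v,q)W]_0+\delta\,w\,[\bU]_0.
\end{align*}
The last term is artificial. It pins the front and removes the translational mode. For a weight $\omega(X,x)$ and a time interval $I$, we set
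\begin{align*}
\sn{W,w}_{\omega,I}&=\|\omega W\|_{L^2}+\big\|\omega|_{x=0}\,(W|_{x=0^+},W|_{x=0^-},w,\nabla w)\big\|_{L^2},\\
\|(f,h)\|_{\omega,I}&=\|\omega f\|_{L^2}+\big\|\omega|_{x=0}\,h\big\|_{L^2},
\end{align*}
where norms are space-time norms over $t\in I$. We omit $I$ when $I=\R$.

We use four known results, under (H1)--(H2). The first two are due to Majda \cite{Ma1,Ma2}, in the form given by M\'etivier \cite[Sections~2--4]{Me01}; see also \cite[Chapter~12]{BGS}. They are insensitive to terms of order zero.

\smallskip\noindent(F1) \emph{Linear well-posedness.} There are positive $\epsilon_1$, $\gamma_0$, $C$ with the following properties, for $\|a\|_{W^{1,\infty}}\leq\epsilon_1$. If $\|(f,h)\|_{e^{-\gamma_0t}}$ is finite, then $\cL_\delta[a](W,w)=(f,h)$ has a unique solution with $\sn{W,w}_{e^{-\gamma_0t}}$ finite. It vanishes for $t<T$ if $(f,h)$ does, a property we call causality. Moreover, for $0<T\leq1$,
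\begin{equation}\label{short}
\|W|_{t=T}\|_{L^2}+\sn{W,w}_{1,(0,T)}
\leq C\big(\|W|_{t=0}\|_{L^2}+\|w|_{t=0}\|_{H^{1/2}}+\|\cL_\delta[a](W,w)\|_{1,(0,T)}\big).
\end{equation}

\smallskip\noindent(F2) \emph{Local existence and continuation.} Consider compactly supported data that are smooth on each side, small in $W^{1,\infty}$ (for $V_0$), and compatible at all orders. They generate a solution to \eqref{syst}, smooth on each side. It may be continued as long as $\|V(t)\|_{W^{1,\infty}}$ stays below a fixed small constant.

\smallskip
To state the next fact, we work on $x>0$ and drop the index $+$. The other side is reduced to this one by $x\mapsto-x$. For a small constant $a=(v,q)$, we set $\A(a)=D_U\cA(\bU+v,q)$, $\F(a,\eta)=\sum_{j\geq1}\eta_jD_UF_j(\bU+v)$ and
\[
\HH(a,\lambda,\eta)=-\A(a)^{-1}(\lambda+\mbi\F(a,\eta)).
\]

\noindent(F3) \emph{Kreiss symmetrizers} \cite{Kr,Me00,MZ}, \cite[Chapter~5]{BGS}. Fix a base point $(0,\mbi\tau_0,\eta_0)$ with $(\tau_0,\eta_0)\neq0$, and fix $M>0$. Near this point there are smooth matrices $S=S^*$ and $Q$ such that
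\begin{equation}\label{kreiss}
\Re(S\HH)\geq c\Re\lambda\quad\text{if }\Re\lambda\geq0,\qquad
\Re(S\HH)=Q^*Q\quad\text{if }\Re\lambda=0,
\end{equation}
and, at the base point,
\begin{equation}\label{Kfamily}
\langle SW,W\rangle\geq M\dist(W,\E^\infty)^2-|W|^2.
\end{equation}
The term $Q^*Q$ comes from the elliptic blocks. The other blocks contribute nothing when $\Re\lambda=0$.

\smallskip\noindent(F4) \emph{Paradifferential calculus} \cite{Me08}. Let $\Op$ be Bony's quantization in the variable $X$. For symbols that are Lipschitz in $X$, products and adjoints are given by principal symbols, up to operators of one order less. Moreover $b\,\partial_j-\Op(\mbi\zeta_jb)$ is bounded on $L^2$ when $b\in W^{1,\infty}$. These remainders vanish for constant coefficients. By linearity or bilinearity, they are $\mathcal O(\|a\|_{W^{1,\infty}})$ for symbols that depend smoothly on a small $a$.

\subsection{High-frequency analysis}

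In this subsection we only assume (H1), (H2) and (S1), and we fix $0\leq\alpha<\alpha_0$. We write $\zeta=(\tau,\eta)$ for the variable dual to $X$, and symbols of $\zeta$ are evaluated at $\lambda=\mbi\tau$. We start with a version of the compensator lemma of \cite{SK} that allows Jordan blocks. It is a special case of the Kalman--Yakubovich--Popov lemma.

\begin{lem}\label{l:comp}
Let $\HH$ be a square matrix and let $M_0$ be Hermitian. Assume that $\langle M_0W,W\rangle>0$ for every eigenvector $W$ of $\HH$ with eigenvalue in $\mbi\R$. Then $M_0+\Re(S'\HH)>0$ for some Hermitian $S'$.
\end{lem}

\begin{proof}
Otherwise, separate the affine space of matrices $M_0+\Re(S'\HH)$ from the cone of positive definite matrices. This gives a nonzero $P\geq0$ with $\HH P+P\HH^*=0$ and $\operatorname{tr}(PM_0)\leq0$. Write $P=YY^*$ with $Y$ injective. The range of $P$ is invariant under $\HH$, so that $\HH Y=Y\HH'$ for some $\HH'$, and $\HH'$ is skew-Hermitian. Diagonalizing $\HH'$ in an orthonormal basis, we find $P=\sum_jW_jW_j^*$, where the $W_j$ are eigenvectors of $\HH$ with eigenvalues in $\mbi\R$. Hence $\operatorname{tr}(PM_0)>0$, a contradiction.
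\end{proof}

\begin{lem}\label{l:sym}
On each side there are Hermitian matrices $S(a,\zeta)$, $S'_\gamma(\zeta)$ and a rectangular matrix $Q(a,\zeta)$, smooth for $a$ small, $|\zeta|=1$ and $\gamma\in[-\alpha,\gamma_0]$, such that $\Re(S\HH)=Q^*Q$ and, at $a=0$,
\begin{gather}
\Re\big(S\A^{-1}(\G-\gamma)\big)+\Re(S'_\gamma\HH)\geq c,\label{sym-int}\\
\sum_\pm\langle S_\pm W_\pm,W_\pm\rangle+C|\B(w,W_+,W_-)|^2\geq c\,(|w|^2+|W_+|^2+|W_-|^2).\label{sym-bd}
\end{gather}
\end{lem}

\begin{proof}
By a partition of unity, it is enough to work near a base point $(0,\mbi\tau_0,\eta_0)$ and to check \eqref{sym-int}--\eqref{sym-bd} at that point.

Let $\mbi\xi_k$ be the purely imaginary eigenvalues of $\HH$ there. The corresponding eigenspaces are
\[
\cV_k=\ker(\tau_0+\xi_k\A+\F(\eta_0)),
\]
and $(\xi_k,\eta_0)\neq0$. Let $\Pi_k$ be the spectral projector of $\xi_k\A+\F(\eta_0)$ onto $\cV_k$. Applying (S1) at frequency $r(\xi_k,\eta_0)$ and letting $r\to\infty$, we see that the spectrum of $\Pi_k\G|_{\cV_k}$ lies in $\{\Re\lambda\leq-\alpha_0\}$. By Lyapunov's theorem, $\cV_k$ has an inner product such that
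\begin{equation}\label{lyap}
\Re\big((\Pi_k\G+\alpha)W,W\big)_k<0,\qquad W\in\cV_k\setminus\{0\}.
\end{equation}

\emph{Step 1. Any $S$ satisfying \eqref{kreiss} induces an inner product on $\cV_k$.} Let $W\in\cV_k$. At the base point, the nonnegative form $\Re(S\HH)$ vanishes at $W$. Hence $\Re(S\HH)W=0$, that is, $W^*S(\HH-\mbi\xi_k)=0$. This means that
\begin{equation}\label{left}
W^*S\A^{-1}=W^*S\A^{-1}\Pi_k.
\end{equation}
Set $h_k^S(W',W)=-\langle S\A^{-1}W',W\rangle$ on $\cV_k$, and differentiate $\langle\Re(S\HH)W,W\rangle$ at the base point. Derivatives of $S$ do not contribute, because $\HH W=\mbi\xi_kW$. The derivative in $\tau$ vanishes, since we are at a minimum, and this shows that $h_k^S(W,W)$ is real. The derivative in $\Re\lambda$ gives
\begin{equation}\label{hk}
h_k^S(W,W)=\partial_{\Re\lambda}\langle\Re(S\HH)W,W\rangle\geq c|W|^2.
\end{equation}

\emph{Step 2. Any family $J_k\in GL(\cV_k)$ extends to a smooth invertible $J$ that commutes with $\HH$.} By constant multiplicity, $\Pi_k$ extends to an eigenprojector $\Pi_k(a,\xi,\eta)$ of $\xi\A(a)+\F(a,\eta)$, holomorphic in $\xi$ near $\xi_k$. The latter matrix is scalar on the range of this projector. It therefore commutes with
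\[
M_k=\Pi_k(a,\xi,\eta)\,J_k\Pi_k\,\Pi_k(a,\xi,\eta).
\]
Let $\Pi_e$ be the spectral projector of $\HH$ associated with the eigenvalues that are not purely imaginary at the base point. Integrating on small circles around the $\xi_k$, set
\[
J=\Pi_e+\sum_k\frac1{2\mbi\pi}\oint M_k\,(\xi+\mbi\HH)^{-1}\,\md\xi.
\]
Since $\xi+\mbi\HH=\A(a)^{-1}(\xi\A(a)+\F(a,\eta)-\mbi\lambda)$, the commutator of $\mbi\HH$ with the integrand is $\A(a)^{-1}M_k\A(a)-M_k$. This is holomorphic in $\xi$, so that $J$ commutes with $\HH$.

At the base point, $J=J_k$ on $\cV_k$, and $J$ fixes the other eigenvectors of $\HH$. Its kernel is invariant under $\HH$ and contains no eigenvector, hence is trivial. Finally, $J$ preserves $\E^\infty$ when $\Re\lambda>0$, thus also at the base point.

\emph{Step 3. Averaging.} Let each $J_k$ run through the signed permutations of an orthonormal basis for $(\cdot,\cdot)_k$. This gives finitely many matrices $J$, which do not depend on $M$. With $S$ given by (F3), set $\widetilde S=\sum_JJ^*SJ$. Then
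\[
\Re(\widetilde S\HH)=\sum_JJ^*\Re(S\HH)J,
\]
so that \eqref{kreiss} holds for $\widetilde S$, with a rectangular $Q$. By \eqref{Kfamily},
\[
\langle\widetilde SW,W\rangle\geq cM\dist(W,\E^\infty)^2-C|W|^2,
\]
with $c$ and $C$ independent of $M$. By (H2), this gives \eqref{sym-bd} when $M$ is large.

Since $\Re(S\HH)$ vanishes on $\cV_k$, formula \eqref{hk} yields $h_k^{\widetilde S}(W,W)=\sum_Jh_k^S(J_kW,J_kW)$. This form is invariant under signed permutations. It is therefore a positive multiple of $(\cdot,\cdot)_k$. By \eqref{left} and \eqref{lyap}, for $W\in\cV_k\setminus\{0\}$ and $\gamma\geq-\alpha$,
\[
\Re\langle\widetilde S\A^{-1}(\G-\gamma)W,W\rangle=-\Re h_k^{\widetilde S}\big((\Pi_k\G-\gamma)W,W\big)>0.
\]
Lemma~\ref{l:comp} provides $S'_\gamma$ for $\gamma=-\alpha$ and $\gamma=\gamma_0$. We interpolate linearly in between.
\end{proof}

\begin{prop}\label{p:hf}
There are $R_0$, $C$, $\epsilon_1$ such that, for $\gamma\in[-\alpha,\gamma_0]$, $\delta\in[0,1]$ and $\|a\|_{W^{1,\infty}}\leq\epsilon_1$,
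\[
\sn{W,w}_{e^{-\gamma t}}\leq C\|\cL_\delta[a](W,w)\|_{e^{-\gamma t}}
+C\,\sn{\mathbf 1_{|D_X|\leq R_0}\,e^{-\gamma t}(W,w)}_1
\]
whenever the left-hand side is finite.
\end{prop}

\begin{proof}
We absorb $e^{-\gamma t}$ in $W$, $w$, $f$ and $h$. By Friedrichs' lemma we may assume smoothness in $X$. By (F4), on each side,
\[
\partial_xW=\big(\Op(\HH)+\A^{-1}(\G-\gamma)\big)W+f',\qquad
\|f'\|_{L^2}\leq C\|f\|_{L^2}+C\epsilon_1\|W\|_{L^2}.
\]
Extend $S$, $S'_\gamma$ and $Q$ by homogeneity of degrees $0$, $-1$ and $1/2$. Let $\chi(\zeta)$ be smooth, zero for $|\zeta|\leq R_0/2$ and equal to $1$ for $|\zeta|\geq R_0$. Set $\Sigma=\Re\Op(\chi^2S)+(\chi^2S'_\gamma)(D_X)$. In operator norm on $L^2$, we have $\partial_x\Sigma=\mathcal O(\epsilon_1)$ and
\[
\Re\Big(\Sigma\big(\Op(\HH)+\A^{-1}(\G-\gamma)\big)\Big)=\Op(\chi Q)^*\Op(\chi Q)+b(D_X)+\mathcal O(\epsilon_1),
\]
where $b\geq(c-C/R_0)\chi^2$ by \eqref{sym-int}.

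Integrate $\partial_x\langle\Sigma W,W\rangle$ over the half-line and add the two sides. Up to $\mathcal O(\epsilon_1)$, the boundary terms are Fourier multipliers. We bound them from below by \eqref{sym-bd}, with $|\zeta|\widehat w$ in place of $w$. The contributions of $S'_\gamma$ and of $(\gamma+\delta)w[\bU]_0$ are smaller by a factor $C/R_0$, and are absorbed. For $R_0$ large, we obtain
\[
c\,\sn{\chi(D_X)(W,w)}_1^2\leq C\epsilon_1\sn{W,w}_1^2+C\|f\|_{L^2}\|W\|_{L^2}+C\|h\|_{L^2}^2.
\]
The claim follows for $\epsilon_1$ small.
\end{proof}

\subsection{Spectral analysis of the pinned problem}

From now on, and until Section~\ref{s:cyl}, we make the assumptions of Theorem~\ref{th:main}. Let $E$ be the determinant obtained from $\Delta$ by replacing its first column with $[\bU]_0$. The determinant associated with $\cL_\delta[0]$ is $\Delta+\delta E$. Moreover $\Delta(\lambda,0)=\lambda E(\lambda,0)$, so that $E(0,0)\neq0$.

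\begin{lem}\label{l:pin}
If $\delta>0$ is small enough, then for $0\leq\Re\lambda\leq\gamma_0$ and $\eta\in\R^{d-1}$,
\[
\Delta+\delta E\neq0,\qquad
\Big|\frac{\delta E}{\Delta+\delta E}\Big|\leq1-c_\delta\min\big(1,|(\lambda,\eta)|^2\big).
\]
\end{lem}

\begin{proof}
In a fixed neighborhood of the origin, $\Delta/E=\lambda'(1+\mathcal O(|\eta|))$ with $\lambda'=\lambda-\lambda_*(\eta)$. By (S3) and Young's inequality, $\Re(\Delta/E)\geq c|\eta|^2-C|\lambda'|^2$. Thus
\[
|\delta+\Delta/E|^2\geq\delta^2+2c\delta|\eta|^2+(\tfrac12-2C\delta)|\lambda'|^2,
\]
which proves the claim there.

Outside this neighborhood, $E/\Delta$ is bounded. At bounded frequencies, this is (S2). At high frequencies, $E/\Delta$ is by Cramer's rule the front response to $(f,h)=(0,[\bU]_0)$, and we apply Proposition~\ref{p:hf}, with $a=0$ and $\delta=0$, to wave packets. It remains to impose $\delta|E/\Delta|\leq1/3$.
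\end{proof}

We fix such a $\delta$.

\subsection{Linear stability}

We call $\omega$ \emph{admissible} if $\log\omega$ is $2\kappa$-Lipschitz in $(X,x)$.

\begin{prop}\label{p:lin}
There are positive $\kappa$, $\epsilon_1$, $C$ such that, when $\|a\|_{W^{1,\infty}}\leq\epsilon_1$, the operator $\cL_\delta[a]$ has a causal right inverse $\cR[a]$ with the following properties, for all admissible $\omega$.
\begin{enumerate}
\item For $I=(-\infty,T)$, $T\leq+\infty$, we have $\sn{\cR[a](f,h)}_{\omega,I}\leq C\|(f,h)\|_{\omega,I}$. Moreover $\cR[a](f,h)$ is the only solution on $I$ for which this norm is finite.
\item For $T>0$,
\begin{multline*}
\|(\omega W)|_{t=T}\|_{L^2}+\sn{W,w}_{\omega,(0,T)}\\
\leq C\big(\|(\omega W)|_{t=0}\|_{L^2}+\|(\omega|_{x=0}w)|_{t=0}\|_{H^{1/2}}+\|\cL_\delta[a](W,w)\|_{\omega,(0,T)}\big).
\end{multline*}
When $T\leq1$, one may replace $\cL_\delta$ with $\cL_0$.
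\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma\in[0,\gamma_0]$. By (S1) and Lemma~\ref{l:pin}, the differential system in $x$ associated with $\cL_\delta[0]$ is invertible, uniformly for $\Re\lambda=\gamma$ and $|\zeta|\leq R_0$. Once the interior equation is solved for $\partial_xW$, the low-frequency part of the terms due to $a$ is $\mathcal O(\epsilon_1)\sn{W,w}_{e^{-\gamma t}}$, because $b\,\partial_jW=\partial_j(bW)-(\partial_jb)W$. Hence Proposition~\ref{p:hf} holds without its last term.

Let $\varphi$ be $2\kappa$-Lipschitz. Apply this estimate to $e^{\min(\varphi,j)}(W,w)$, absorb the commutators, which are $\mathcal O(\kappa)$, and let $j\to\infty$. Whenever $\sn{W,w}_{e^{-\gamma t}}$ is finite, we get
\[
\sn{W,w}_{e^{\varphi-\gamma t}}\leq C\|\cL_\delta[a](W,w)\|_{e^{\varphi-\gamma t}}.
\]
For compactly supported $(f,h)$, let $\cR[a](f,h)$ be the solution given by (F1). Taking $\varphi$ linear in $t$, we lower $\gamma$ from $\gamma_0$ to $0$ in finitely many steps, and we then take $\varphi=\log\omega$. By density and causality, this defines $\cR[a]$ and proves the bound in (1). For uniqueness, multiply a solution by a time cut-off that vanishes near $T$, and by a cut-off in $(X,x)$ at scale $j$. Then use uniqueness and causality in (F1), and let $j\to\infty$.

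For $T\leq1$, (2) is \eqref{short} applied to $\omega(W,w)$. For $T>1$, combine this with (1) applied to $\min(t_+,1)(W,w)$, and with the same short-time bound on $(T-1,T)$ applied to $(t-T+1)(W,w)$.
\end{proof}

\section{Reduction to the dynamics of the front}\label{s:red}

\subsection{Preparation of the data}\label{s:data}

By (H2) with $\Re\lambda=0$, the vectors $[F_j(\bU)]_0$, $0\leq j\leq d-1$, are linearly independent. For small $V$, the jump condition therefore gives
\begin{equation}\label{slope}
\nabla\psi=\mathcal P(V|_{x=0^+},V|_{x=0^-}),\qquad \mathcal P\text{ smooth},\quad\mathcal P(0,0)=0.
\end{equation}
We shall often use the product rule
\begin{equation}\label{prod}
H^{s_1}(\R^k)\cdot H^{s_2}(\R^k)\subset H^{s_3}(\R^k)
\qquad\text{if }s_1,s_2\geq s_3\geq0\text{ and }s_1+s_2-s_3>k/2.
\end{equation}

\begin{lem}\label{l:data}
Any small $H^s$-compatible pair $(V_0,\psi_0)$ is a locally uniform limit of data $(V_0^j,\psi_0^j)$ as in \textup{(F2)}, up to the constant $\psi_0(0)$, with $\|V_0^j\|_{H^s_\ul}\leq C\|V_0\|_{H^s_\ul}$ and $\osc(\psi_0^j;\cdot)\leq C\osc(\psi_0;\cdot)$.
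\end{lem}

\begin{proof}
Consider first any pair with $(V_0,\nabla_y\psi_0)$ small in $H^s_\ul\times H^{s-1/2}_\ul$. For $k\geq1$, the $k$th compatibility condition prescribes
\[
\psi_{k+1}[\bU+V_0]_0+\big[(-D_U\cA)^{k+1}\partial_x^kV_0\big]_0
\]
in terms of $\psi_0,\dots,\psi_k$, of the traces of $\partial_x^lV_0$ for $l<k$, and of their derivatives in $y$. By (H2) at $(\lambda,\eta)=(1,0)$, it determines pointwise $\psi_{k+1}$ and corrections to the traces of $\partial_x^kV_0$ that lie in $\E_\pm^\infty(1,0)$. The same is true for $k=0$, by the implicit function theorem.

By \eqref{prod}, for $k<s$, these successive corrections are bounded in $H^{s-k-1/2}_\ul$ by a constant times the size of the pair. They depend on the pair locally and continuously, and they vanish for compatible pairs. Lifting them by a trace lifting with compactly supported kernel makes the pair compatible.

Now let $(V_0,\psi_0)$ be compatible, with $\psi_0(0)=0$. By \eqref{slope}, $\|\nabla_y\psi_0\|_{H^{s-1/2}_\ul}\leq C\|V_0\|_{H^s_\ul}$. Cut off both functions at scale $j$, mollify them on each side, and apply the correction above. The bound on oscillations is preserved, since $\osc(\psi_0;j)/j\leq2\osc(\psi_0;r)/r$ for $r\leq j$. The conditions of order $k\geq s$ are then enforced by a Borel series $\sum_{k\geq s}b^\pm_k(y)x^k\chi(x/r_k)$, with $\chi$ a cut-off function. This series is arbitrarily small in $H^s$ if the $r_k$ are small enough.
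\end{proof}

From now on, $(V,\psi)$ is a solution on $[0,T]$ given by (F2), $\epsilon=\|V_0\|_{H^s_\ul}>0$ and $a=(V,\nabla\psi)$. We extend $(V,\psi)$ by $(V_0,\psi_0)$ for $t<0$. As a coefficient, $a$ is extended from $[0,T]$ by its values at the endpoints. We set
\[
\cN_0(t)=\sum_{k=0}^s\|\partial_t^kV(t)\|_{H^{s-k}_\ul},\qquad
\cN(t)=\cN_0(t)+\sum_\pm\sup_y\|V|_{x=0^\pm}\|_{H^s(((t-1)_+,t)\times B(y,1))}.
\]

We write $Z=(Z_0,Z_1,\dots,Z_{d-1})$ for increments of $X$. Let $\theta=\theta_1*\theta_1$, where $\theta_1$ is a smooth probability density supported in $\{Z_0\geq0,\ |Z|\leq\varrho/2\}$. The small constant $\varrho$ is fixed in the next two propositions. The mollified front
\[
\phi=\theta*\psi
\]
is defined for $t\leq T$. For $t\leq0$ it equals a function $\phi_0(y)$, and $\osc(\phi_0;\cdot)\leq\osc(\psi_0;\cdot)$.

\subsection{Nonlinear damping}

\begin{prop}\label{p:damp}
If $\varrho$ and $\sup_{[0,T]}\cN$ are small enough, then
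\[
\cN(T)\leq C\epsilon\,e^{-\kappa T/2}+C\sup_{0\leq t\leq T}e^{-\kappa(T-t)/2}\|\nabla\phi(t)\|_{L^\infty}.
\]
\end{prop}

\begin{proof}
Let $q=\nabla\psi$. By \eqref{slope}, the derivatives of $q$ of order $k\leq s-1$ are $\mathcal O(\cN_0(t))$ in $H^{s-k-1/2}_\ul$ at time $t$. Since $s-1>d/2$, we have $\|a\|_{W^{1,\infty}}\leq C\sup\cN_0$. Solving the interior equation for $\partial_tV$ or for $\partial_xV$, and using \eqref{prod}, we find by induction
\begin{equation}\label{normal}
\cN_0(0)\leq C\epsilon,\qquad
\cN_0(t)\leq C\sum_{|\beta|\leq s}\|\partial_X^\beta V(t)\|_{L^2_\ul}+C\cN_0(t)^2.
\end{equation}

Let $(W_\beta,w_\beta)=\partial_X^\beta(V,\psi-\psi_*)$, where $|\beta|\leq s$ and $\psi_*$ is a constant. We claim that the $L^2$ norm of $\cL_0[a](W_\beta,w_\beta)$ on any unit cell with times in $((t-1)_+,t)$ is at most $C\sup_{[(t-1)_+,t]}\cN^2$.

This is clear for $\beta=0$, and for the term $(D_Ug(\bU+V)-\G_\pm)W_\beta$. Every other interior term is a bounded function times a product of at least two factors $\partial^{k_i}(\partial V)$ or $\partial^{l_j}(\partial q)$. At least one factor is of the first kind, and $k=\sum k_i$, $l=\sum l_j$ satisfy $k+l\leq s-1$.
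\begin{itemize}
\item If $l\leq s-2$, then at fixed time the factors of the first kind have their product in $H^{s-1-k}\subset L^2_xH_y^{s-1-k}$. The others have their product in $H_y^{s-3/2-l}$. We conclude by \eqref{prod} in dimension $d-1$.
\item If $l=s-1$, the product is $\partial V\,\partial^sq$. We bound $\partial V$ in $L^\infty$ and use the trace part of $\cN$.
\end{itemize}
Boundary terms are products of at least two factors $\partial^{l_j}(\partial(V|_{x=0^\pm},q))$ with $\sum l_j\leq s-2$, and \eqref{prod} applies again. This proves the claim.

We now apply Proposition~\ref{p:lin}(2) with $\omega=e^{-\kappa(|t-T|+|x-x_*|+|y-y_*|)}$, and take suprema over $(x_*,y_*)$. For $T\leq1$, we use $\cL_0$ and $\psi_*=\psi_0(y_*)$. With \eqref{normal}, this gives $\cN\leq C\epsilon$ on $[0,1]$. In general, we take $\psi_*=\psi(T,y_*)$. For $|\beta|\geq1$, the pinning term $\delta w_\beta[\bU]_0$ is controlled by the estimate of order $|\beta|-1$. For $\beta=0$, it is controlled by integrating $\nabla\psi$. Hence
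\begin{equation}\label{damp0}
\cN(T)\leq C\epsilon\,e^{-\kappa T}+C\sup_{0\leq t\leq T}e^{-\kappa(T-t)/2}\big(\|\nabla\psi(t)\|_{L^\infty}+\cN(t)^2\big).
\end{equation}
For $t\geq1$, we have $\|\nabla(\psi-\phi)(t)\|_{L^\infty}\leq C\varrho\sup_{[t-1,t]}\cN$. Since \eqref{damp0} also holds at all earlier times, we may absorb this term and the quadratic one in $\sup_te^{\kappa t/2}\cN(t)$.
\end{proof}

\subsection{Tilted waves and their kernels}

For small $p\in\R^{d-1}$, System~\eqref{syst} has a solution
\[
(V^p(x),\,P\cdot X),\qquad P=P(p)=(H(p),p),
\]
with $H$ smooth, $H(0)=0$ and $|V^p|+|\partial_xV^p|\leq C|p|e^{-c|x|}$. Indeed, by (S1), $\bU_\pm$ are hyperbolic equilibria of $D_U\cA(U,P)U'=g(U)$. We look for $P_0$, a point of the stable manifold of $\bU_+$ and a point of the unstable manifold of $\bU_-$ that satisfy the jump condition. The Jacobian of these $n$ equations is $\pm E(0,0)\neq0$, so the implicit function theorem applies.

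Let $\cL^p$ be the linearization of \eqref{syst} about this wave, with the pinning term added. It differs from $\cL_\delta[(V^p,P)]$ by an interior term bounded by $C|p|e^{-c|x|}(|W|+|\nabla w|)$. We may assume that $4\kappa\leq c$. By a Neumann series, $\cL^p$ has an inverse $\cR^p$ as in Proposition~\ref{p:lin}(1), uniformly in small $p$. This inverse commutes with translations in $X$.

The map that sends $w$ to the front component of $\cR^p(0,\delta w[\bU]_0)$ is therefore the convolution with a real distribution $k_1$ supported in $\{Z_0\geq0\}$. We denote by $k_m$ its $m$th convolution power, and by $k_m^\pm$ the positive and negative parts of $k_m$. The dependence on $p$ is left implicit. Since $\cL^p(0,1)=(0,\delta[\bU]_0)$, each $k_m$ has mass one.

\begin{lem}\label{l:kernel}
There are $m_0$, $c_0>0$ and a vector $\bar Z=\bar Z(p)$, with $\bar Z_0\geq2c_0$, such that the following holds uniformly in small $p$. For $m\geq m_0$, the kernel $k_m$ is a $\mathscr C^1$ function and, with $Y=Z-m\bar Z$,
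\begin{align}
|\nabla^lk_m(Z)|&\leq Cm^{-(d+l)/2}\exp\Big(-\frac{c|Y|^2}{m+|Y|}\Big),&&l=0,1,\label{upper}\\
k_m(Z)&\geq c\,m^{-d/2}\exp\Big(-\frac{C|Y|^2}{m}\Big),&&|Y|\leq c_0m.\label{lower}
\end{align}
In particular,
\begin{equation}\label{tail}
k_m^-(Z)+|k_m(Z)|\,\mathbf 1_{|Y|\geq c_0m}\leq Ce^{-c(m+|Z|)}.
\end{equation}
\end{lem}

\begin{proof}
Define $\cK_p$ by $k_1*e^{-\xi\cdot X}=\cK_p(\xi)e^{-\xi\cdot X}$. The bound on $\cR^p$ with weight $e^{-\kappa(|X|+|x|)}$ shows that $\cK_p$ is holomorphic for $|\Re\xi|<\kappa$, with $|\cK_p(\xi)|\leq C/(1+|\xi|)$. Inserting in $\cL^p$ the solution obtained for $p=0$ shows that $\cK_p\to\cK_0$ locally uniformly as $p\to0$. By Cramer's rule,
\[
\cK_0(-\mbi\zeta)=\frac{\delta E}{\Delta+\delta E}(\mbi\tau,\eta),
\]
which equals $\delta/(\delta+\mbi\tau)$ when $\eta=0$. We set $\bar Z=\nabla\cK_p(0)$, so that $\bar Z_0$ is close to $1/\delta$.

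By Lemma~\ref{l:pin}, the Hessian of $\log\cK_p$ is uniformly positive definite at small real $\xi$, for small $p$. For such $\xi$ and all real $\zeta$, we deduce that
\begin{equation}\label{dom}
|\cK_p(\xi+\mbi\zeta)|\leq\cK_p(\xi)\,(1+c|\zeta|^2)^{-1/2}.
\end{equation}
This uses Taylor's formula for small $\zeta$, Lemma~\ref{l:pin} and continuity for intermediate $\zeta$, and the decay of $\cK_p$ for large $\zeta$. For $m\geq d+2$,
\[
k_m(Z)=e^{-\xi\cdot Z}\cK_p(\xi)^m\int_{\R^d}e^{-\mbi\zeta\cdot Z}\Big(\frac{\cK_p(\xi+\mbi\zeta)}{\cK_p(\xi)}\Big)^m\frac{\md\zeta}{(2\pi)^d}.
\]
We also have $0\leq\log\cK_p(\xi)-\bar Z\cdot\xi\leq C|\xi|^2$. The choice $\xi=cY/(m+|Y|)$, in this formula and in its derivative, gives \eqref{upper}.

If $|Y|\leq c_0m$, choose instead $\xi$ such that $\nabla\log\cK_p(\xi)=Z/m$. Then $|\xi|\leq C|Y|/m$, and the prefactor is at least $e^{-C|Y|^2/m}$. After rescaling $\zeta$ by $m^{-1/2}$, the integrand differs from a nondegenerate centered Gaussian by a quantity that tends to zero locally uniformly. The bound \eqref{dom} provides domination. This gives \eqref{lower}. Finally, $|Y|\geq c_0m$ implies $|Y|\geq c(m+|Z|)$, whence \eqref{tail}.
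\end{proof}

For $p=0$, write $\bar Z=\bar Z_0(1,\bar v)$ and $\cG_l=\sum_{m\geq m_0}|\nabla^lk_m|$. For $t\geq0$ and $l=0,1$,
\begin{equation}\label{green}
\cG_l(t,y)\leq\frac{C\,e^{-c|y-\bar vt|/\sqrt{1+t}}}{(1+t)^{(d-1+l)/2}},
\qquad \cG_0(t,y)\leq Ce^{-c|y|}\quad\text{if }|y|\geq C(1+t).
\end{equation}
Indeed, when $m\leq C(1+t)$, the exponential in \eqref{upper} is at most $C\exp(-c(|t-m\bar Z_0|+|y-\bar vt|)/\sqrt m)$, which we sum over $m$. When $m$ or $|y|$ exceeds a large multiple of $1+t$, it is at most $e^{-c(m+|y|)}$.

\subsection{A renewal equation for the front}

We write $\md_Zu(X)=u(X-Z)-u(X)$.

\begin{prop}\label{p:ren}
Assume that $\varrho$, $|p|$ and $\sup_{[0,T]}\cN$ are small enough, and let $u=\phi-P(p)\cdot X$. For any $N\geq1$, $l\in\{0,1\}$ and $X=(t,y)$ with $0\leq t\leq T$,
\begin{equation}\label{ren}
|\nabla^l(u-k_N*u)(X)|\leq C_N\int_{Z_0\geq0}e^{-\kappa|Z|}|\md_Zu(X)|^2\,\md Z+C_N(\epsilon+|p|)e^{-\kappa t/2}.
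\end{equation}
\end{prop}

\begin{proof}
Let $W=V-V^p$, $w=\psi-P\cdot X$ and $\epsilon_p=\epsilon+|p|$. Then $\cL^p(W,w)=(f,h+\delta w[\bU]_0)$. For negative times, $f$ and $h$ are $\mathcal O(\epsilon_p)$. For positive times,
\[
|f|\leq C(|W|+|\nabla w|)(|W|+|\nabla_{X,x}W|+|\nabla w|),\qquad
|h|\leq C\sum_\pm\big(\big|W|_{x=0^\pm}\big|+|\nabla w|\big)^2.
\]
By the Sobolev embedding in $x$, for positive times,
\[
\|e^{-\kappa|x|}f\|_{L^2_x}+|h|\leq C\mathcal Q,\qquad
\mathcal Q:=\|e^{-\kappa|x|/2}(W,\nabla_{X,x}W)\|_{L^2_x}^2+|\nabla w|^2.
\]

By uniqueness, $w-k_1*w$ is the front component of $\cR^p(f,h)$. Iterating, we get $w-k_N*w=\mathcal S(f,h)$, where $\mathcal S$ is causal, translation invariant and bounded for all admissible weights. Since $u-\theta*w$ is constant,
\[
\nabla^l(u-k_N*u)=\nabla^l\theta_1*\mathcal S(\theta_1*(f,h)).
\]
We use the weight $e^{-\kappa(|X-X'|+|x|)}$ in the variables $(X',x)$, and Minkowski's inequality for the inner convolution. This bounds the left-hand side of \eqref{ren} by
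\[
C_N\big(I+\epsilon_pe^{-\kappa t/2}\big),\qquad
I:=\int_{0<t'<t}e^{-\kappa|X-X'|}\mathcal Q(X')\,\md X'.
\]

To estimate $I$, let $\omega=e^{-\kappa(|X-X'|+|x|)/2}$ and $w_*=\theta*w(X)$. Let $\epsilon_2$ be a small bound for $\cN+|p|$. Below, $L^2$ norms of functions of $X'$ are taken over $t'<t$, at $x=0$. The bound on $\cR^p$, applied to $(W,w-w_*)$, gives
\[
\sn{W,w-w_*}_{\omega,(-\infty,t)}\leq C\|\omega(w-w_*)\|_{L^2}+C\epsilon_2I^{1/2}+C\epsilon_pe^{-\kappa t/4}.
\]
As $\|\omega(w-\theta*w)\|_{L^2}\leq C\varrho\|\omega\nabla w\|_{L^2}$, we may replace $w$ with $\theta*w$ on the right when $\varrho$ is small.

Next, $\partial_jW=\partial_jV$ and $\nabla\partial_jw=\nabla\partial_j\psi$. Differentiating \eqref{syst} shows that, for positive times, $\cL_0[a](\partial_jW,\partial_jw)$ has no boundary part, and that its interior part is bounded by $C\epsilon_2(|\partial_jW|+|\nabla\partial_jw|)$. Since $\omega$ decays in $x$, this term is absorbed in Proposition~\ref{p:lin}(2). Thus
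\[
\sn{\partial_jW,\partial_jw}_{\omega,(0,t)}\leq C\|\omega\,\partial_jw\|_{L^2}+C\epsilon_pe^{-\kappa t/4}.
\]
Finally, the equations give $|\partial_xW|\leq C(|W|+|\nabla W|+|\nabla w|)$. Combining these bounds and absorbing $\epsilon_2I^{1/2}$, we get
\[
I\leq C\|\omega(\theta*w-w_*)\|_{L^2}^2+C\epsilon_p^2e^{-\kappa t/2},
\]
which proves \eqref{ren}.
\end{proof}

\section{Stability of Riemann shocks}\label{s:stab}

Set
\[
\mu(t)=\frac{\epsilon+\osc(\psi_0;\sqrt{1+t})}{\sqrt{1+t}}.
\]
Note that $\mu(t)\leq C\epsilon$ and that $\sqrt{1+t}\,\mu(t)$ is nondecreasing. Theorem~\ref{th:main} will follow from Proposition~\ref{p:damp} and the next bound.

\begin{prop}\label{p:boot}
There is $C_*$ with the following property. For every $\Gamma\geq1$ there is $\epsilon_\Gamma>0$ such that, if $\epsilon\leq\epsilon_\Gamma$ and $\cN(t)\leq\Gamma\mu(t)$ on $[0,T]$, then $\|\nabla\phi(T)\|_{L^\infty}\leq C_*\mu(T)$.
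\end{prop}

We make the assumptions of this proposition until the end of its proof. Constants do not depend on $\Gamma$, $T$ or the data, whereas $\epsilon$ is small depending on $\Gamma$. We write $\mu=\mu(T)$ and $R=\sqrt{1+T}$. Then
\begin{gather}
\epsilon\leq\mu R,\qquad|\nabla\phi_0|\leq C\epsilon,\qquad|\phi_0(y)-\phi_0(y')|\leq\mu(R+|y-y'|),\label{init}\\
|\nabla\phi(t,y)|\leq C\Gamma\min\Big(\epsilon,\frac{\mu R}{\sqrt{1+t_+}}\Big),\qquad t\leq T.\label{boot}
\end{gather}
All tilts below satisfy $|p|\leq\sqrt\epsilon$. Thus $u=\phi-P(p)\cdot X$ has an arbitrarily small gradient.

\subsection{Mean value inequalities}

Fix $\kappa'>0$ such that $10\kappa'$ is smaller than $\kappa$ and than the rate $c$ in \eqref{tail}. Let $\rho$ be the probability density proportional to $e^{-\kappa'|Z|}\mathbf 1_{Z_0\geq0}$. With $K=k_N$, set
\[
\Omega_m=\sum_{0\leq j<m}K^{*j}*\rho,\qquad1\leq m\leq\infty.
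\]
By \eqref{tail}, $\sum_{j\geq1}k_{jN}^-*\rho\leq\rho/2$ when $N$ is large. Then $\Omega_m$ lies between $\rho+\sum_{1\leq j<m}k_{jN}^+*\rho$ and half of this function. Consequently,
\begin{equation}\label{temper}
0\leq\Omega_m(Y)\leq2e^{\kappa'|Z|}\,\Omega_m(Y+Z)\qquad\text{whenever }Z_0\geq0.
\end{equation}

\begin{lem}\label{l:CH}
One can fix $N$ and $\Lambda\geq1$ so that the following holds. Let $z=e^{\pm\Lambda u}$, and let $\omega=\Omega_m(X_*-\cdot)$, where $X_*$ has time at most $T$ and $1\leq m\leq\infty$. If $m=\infty$, assume that $p=0$. Then
\[
\int_{t>0}\omega\,(z-K*z)\,\md X\leq C(\epsilon+|p|)\int_{t>0}\omega\,z\,e^{-\kappa't}\,\md X.
\]
\end{lem}

\begin{proof}
All integrals converge, by \eqref{upper} and \eqref{green}, once $\Lambda\|\nabla u\|_{L^\infty}$ is small. With $\Upsilon(b)=e^b-1-b\geq0$, we have
\[
\frac{z-K*z}{z}=\pm\Lambda(u-K*u)-\int K(Z)\,\Upsilon(\pm\Lambda\,\md_Zu)\,\md Z.
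\]
Introduce
\[
\cD=\int_{B(N\bar Z,2)}|\md_Zu|^2\,\md Z,\qquad
\cJ=\int_{Z_0\geq0}e^{-4\kappa'|Z|}|\md_Zu|^2\,\md Z.
\]
Given $N$ and $\Lambda$, we may assume that $\Lambda|\md_Zu|\leq\kappa'|Z|$ for all $Z$, and that $\Lambda|\md_Zu|\leq1$ on $B(N\bar Z,2)$. We have $\Upsilon(b)\geq b^2/4$ for $|b|\leq1$, and $\Upsilon(b)\leq b^2e^{|b|}$ always. Hence \eqref{ren}, \eqref{lower} and \eqref{tail} give
\begin{equation}\label{CH1}
\frac{z-K*z}{z}\leq-cN^{-d/2}\Lambda^2\cD+\big(C_N\Lambda+Ce^{-cN}\Lambda^2\big)\cJ+C_N\Lambda(\epsilon+|p|)e^{-\kappa't}.
\end{equation}

We now control $\cJ$ by $\cD$ on average. If $|Y-Y'|\leq1$, compare both $u(Y)$ and $u(Y')$ with $u(Y-Z)$, and average over $Z\in B(N\bar Z,1)$. This gives $|u(Y)-u(Y')|^2\leq C(\cD(Y)+\cD(Y'))$. With $L=\lceil|Z|\rceil$, it follows that
\[
|\md_Zu(X)|^2\leq CL\sum_{j=0}^L\cD(X-jZ/L).
\]
By \eqref{temper}, $(\omega z)(X)\leq2e^{2\kappa'|Z|}(\omega z)(X-jZ/L)$. Points of the chain with negative time occur only if $|Z|\geq t$, and there $\cD\leq C_N(\epsilon+|p|)^2$. Therefore
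\[
\int_{t>0}\omega z\,\cJ\leq C\int_{t>0}\omega z\,\cD+C_N(\epsilon+|p|)^2\int_{t>0}\omega z\,e^{-\kappa't},
\]
with $C$ independent of $N$. Integrate \eqref{CH1} against $\omega z$. If we choose first $N$ and then $\Lambda$ large, the total coefficient of $\int\omega z\,\cD$ is negative.
\end{proof}

We now introduce two nonlinear averages of the front,
\[
\phi^\pm(X;p)=P(p)\cdot X+u^\pm(X),\qquad u^\pm=\pm\frac1\Lambda\log\big(\rho*e^{\pm\Lambda u}\big).
\]
They satisfy
\begin{equation}\label{soft}
|\nabla_p\phi^\pm|\leq C,\qquad
|\phi^\pm(X;p)-\phi(X)|\leq C|p|+\frac{C\Gamma\mu R}{\sqrt{1+t_+}}.
\end{equation}
Indeed, $\nabla_p\phi^\pm$ is the mean of $\nabla_p(P\cdot Z)$ for a probability density bounded by $Ce^{-\kappa'|Z|/2}$. The second bound follows from \eqref{boot} and $1+t_+\leq(1+(t-Z_0)_+)(1+Z_0)$.

Let $\pi_m$ be the probability measure proportional to the restriction of $K^{*m}$ to $B(mN\bar Z,c_0mN)$. On its support, $cm\leq Z_0\leq|Z|\leq Cm$. By \eqref{lower}, for large $m$, it dominates a fixed multiple of the uniform probability measure on $B(mN\bar Z,\sqrt m)$.

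\begin{lem}\label{l:mean}
There is $C_1$ such that, for $X=(t,y)$ with $t\leq T$,
\begin{align}
\int e^{\pm\Lambda\,\md_Zu^\pm(X)}\,\md\pi_m(Z)&\geq1-Ce^{-cm}\qquad\text{if }t\geq C_1m,\label{mean}\\
\pm\big(\phi^\pm(X;0)-\phi_0(y)\big)&\leq C_1\mu\,(R+t_+).\label{barrier}
\end{align}
\end{lem}

\begin{proof}
We have $\rho*z-K^{*m}*\rho*z=\Omega_m*(z-K*z)$. For negative times, $|z-K*z|\leq Cz$. By Lemma~\ref{l:CH}, the value of this expression at $X$ is at most
\[
C\int\Omega_m(Z)\,z(X-Z)\,e^{-\kappa'(t-Z_0)_+}\,\md Z.
\]
For a small $c$, we have $z(X-Z)\leq e^{c|Z|}z(X)$ and $e^{-\kappa'(t-Z_0)_+}\leq e^{c|Z|-ct}$. By \eqref{upper}, the last integral is at most $Ce^{Cm-ct}z(X)$. This is at most $Ce^{-m}\rho*z(X)$ if $t\geq C_1m$. Dividing by $\rho*z(X)$ gives \eqref{mean} with $K^{*m}$ in place of $\pi_m$. By \eqref{tail}, replacing $K^{*m}$ with $\pi_m$ costs $Ce^{-cm}$.

For \eqref{barrier}, take $p=0$ and normalize $\phi_0(y)=0$. Split $z-1=z_1+z_2$, with $z_1$ supported in positive times and $z_2$ in nonpositive times. By causality,
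\[
\rho*z_1=\Omega_\infty*(z_1-K*z_1)=\Omega_\infty*\big(\mathbf 1_{t>0}(z-K*z+K*z_2)\big).
\]
Let $\Phi(r)=\mu(R+r)e^{\Lambda\mu(R+r)}$. By \eqref{init}, $|z_2(t',y')|\leq\Lambda\Phi(|y-y'|)$. By \eqref{init} and \eqref{boot}, for $t'>0$,
\[
\big(\epsilon ze^{-\kappa't'}+|K*z_2|\big)(t',y')\leq Ce^{-ct'}\Phi(|y-y'|).
\]
By \eqref{green}, $\Omega_\infty(t'',\cdot)$ has bounded mass, and it is at most $Ce^{-c|y''|}$ at points with $|y''|\geq C(1+t'')$. Lemma~\ref{l:CH} thus yields
\[
\rho*z(X)\leq1+C\Phi(Ct_+)\leq e^{C\mu(R+t_+)},
\]
where we have used $1+be^b\leq e^{2b}$ for $b\geq0$. This is \eqref{barrier}.
\end{proof}

\subsection{Modulus of continuity of the front}

\begin{lem}\label{l:mod}
If $T\geq\mu^{-1/2}$, then for $T/2\leq t\leq T$,
\[
|\phi(t,y)-\phi(t,y')|\leq C\mu\Big(\mu^{-1/4}+|y-y'|+\frac{T-t}{R}\Big).
\]
\end{lem}

\begin{proof}
We double all variables, time included. Consider $X=(t,y)$ and $X'=(t',y')$ with $t,t'\leq T$ and $r=|X-X'|\geq1$. Set $\bar t=(t+t')/2$, $\underline t=\min(t,t')$ and
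\[
\Theta=C_2\,\mu\Big(\mu^{-1/4}+r+4\sqrt r+R\,(1-e^{-\nu\upsilon})\Big),\qquad
\upsilon=\frac rR+\frac{T-\bar t}{R^2}.
\]
The constants $C_2$ and $\nu\geq8$ are chosen below, independently of each other and of $\Gamma$. Let $p(X,X')=\nabla_y\Theta$, so that $|p|\leq C_2(3+\nu)\mu$. We claim that
\[
\Psi(X,X'):=\phi^+(X;p(X,X'))-\phi^-(X';p(X,X'))-\Theta\leq0.
\]
By \eqref{soft}, this implies the lemma when $|y-y'|\geq1$. The case $|y-y'|\leq1$ follows from \eqref{boot}.

\emph{Step 1. Small times and small distances.} If $\bar t\leq3T/4$, then $\upsilon\geq1/8$, so that $R(1-e^{-\nu\upsilon})\geq R/2$. Otherwise $\underline t\geq T/2$. Note also that terms $C|p|$ are negligible with respect to $\mu^{3/4}$.

Suppose that $\underline t\leq\sqrt r+\mu^{-1/4}$. By \eqref{barrier}, \eqref{init} and the first bound in \eqref{soft},
\[
\phi^+-\phi^-\leq C\mu(R+r+\mu^{-1/4})+C|p|.
\]
If $\underline t\geq T/2$, we also have $R\leq2(r+\mu^{-1/4})$. Thus, in both cases, $\Psi\leq0$ for $C_2$ large. This fixes $C_2$.

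Suppose that $\underline t\geq\mu^{-1/4}$ and $r\leq\mu^{-1/10}$. By \eqref{boot} and \eqref{soft},
\[
\phi^+-\phi^-\leq C\Gamma\mu R\,r\,(1+\underline t)^{-1/2}+C|p|.
\]
The first term is at most $C\Gamma\mu^{1/40}\mu R$. It is at most $C\Gamma\mu^{9/10}$ if $\underline t\geq T/2$. Again $\Psi\leq0$, for $\epsilon$ small.

\emph{Step 2. An almost maximal pair.} Assume that the claim fails. By Step~1, $\Psi>0$ implies $\underline t>\sqrt r$ and $r>\mu^{-1/10}$. In particular $r\leq T^2$ there, and $\sup\Psi$ is finite. We may thus choose $(X,X')$ such that $\Psi(X,X')>0$ and $\Psi(X,X')\geq\sup\Psi-\mu r^{-2}$. We freeze $p=p(X,X')$, and with it $P$, $u^\pm$ and the kernels.

Viewing $\Theta$ as a function of $(r,\bar t)$, set
\[
m=\lceil r^{1/10}\rceil,\qquad \fe=\frac{\mu m^2}{r},\qquad
\fc=-\partial_r^2\Theta=C_2\mu\Big(r^{-3/2}+\frac{\nu^2}{R}e^{-\nu\upsilon}\Big).
\]
For small $\epsilon$, the integer $m$ is large, $C_1m\leq\underline t$, $e^{-cm}\leq r^{-12}\leq\mu r^{-2}$, and $\nu m/R$ is small. Hence $\fc$ changes by a factor at most $2$ when the two points move by $\mathcal O(m)$. Moreover,
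\[
|\partial_{\bar t}\Theta|\leq\fc/\nu,\qquad|\partial_r\partial_{\bar t}\Theta|\leq\fc/R,\qquad
\fc+|\nabla^2_{X,X'}\Theta|\leq C_\nu\,\mu/r.
\]
Let $b_+(Z)=\md_Zu^+(X)$ and $b_-(Z')=-\md_{Z'}u^-(X')$. For $Z,Z'\in\{0\}\cup\operatorname{supp}\pi_m$, almost maximality and \eqref{soft} give
\begin{multline}\label{max}
b_+(Z)+b_-(Z')\leq P\cdot(Z-Z')+\Theta(X-Z,X'-Z')-\Theta(X,X')\\
+C\,|p(X-Z,X'-Z')-p|+\mu r^{-2}.
\end{multline}
Set $\varkappa=H(p)-\frac12\partial_{\bar t}\Theta$. Taking $Z'=0$, then $Z=0$, we find on the support of $\pi_m$ that $b_\pm(Z)\leq\pm\varkappa Z_0+C_\nu\fe$. Since $Z_0\geq cm$ there, the two inequalities \eqref{mean} force $m|\varkappa|\leq C_\nu\fe$. Therefore, for some $\fe'=C_\nu\fe$,
\begin{equation}\label{flat}
b_\pm\leq\fe'\qquad\text{on }\operatorname{supp}\pi_m.
\end{equation}

\emph{Step 3. Coupling.} Let $\mathbf e=(X-X')/r$. Write $\pi_m$ as the sum of a fixed multiple of the uniform probability measure on $B(mN\bar Z,\sqrt m)$ and of a nonnegative remainder. On the first part, let $Z'$ be the mirror image of $Z$ in the hyperplane through $mN\bar Z$ orthogonal to $\mathbf e$. On the remainder, let $Z'=Z$. Both $Z$ and $Z'$ have law $\pi_m$. Writing $\mathbf E$ for expectations, we have
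\[
Z-Z'=\varsigma\,\mathbf e,\qquad|\varsigma|\leq2\sqrt m,\qquad\mathbf E\varsigma=0,\qquad\mathbf E\varsigma^2\geq c_3m.
\]
After this move, the direction $\mathbf e$ is unchanged, $r$ becomes $r-\varsigma$, and $\bar t$ decreases by at most $Cm$. In particular $p$ changes by at most $C\fc\sqrt m$. Thus \eqref{max} gives
\[
b_+(Z)+b_-(Z')\leq\Xi:=\varsigma\,(P\cdot\mathbf e-\partial_r\Theta)-\frac{\fc}4\varsigma^2+\frac{C_3}{\nu}\fc m+C\fc\sqrt m+\mu r^{-2},
\]
where $c_3$ and $C_3$ depend only on the kernels. We fix $\nu$ so that $C_3/\nu\leq c_3/16$. Then, for small $\epsilon$,
\[
\mathbf E\,\Xi\leq-c_3\fc m/8\leq-c\mu r^{-7/5}.
\]
Furthermore, $|P\cdot\mathbf e-\partial_r\Theta|\leq|\varkappa|+|\partial_{\bar t}\Theta|$, so that $|\Xi|\leq C\fe$.

By \eqref{flat}, $(e^{\Lambda\fe'}-e^{\Lambda b_+})(e^{\Lambda\fe'}-e^{\Lambda b_-})\geq0$. Hence
\[
e^{\Lambda b_+(Z)}+e^{\Lambda b_-(Z')}\leq e^{\Lambda\fe'}+e^{\Lambda(\Xi-\fe')}\leq2+\Lambda\Xi+C\fe^2.
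\]
Taking expectations and using \eqref{mean}, we obtain
\[
-C\mu r^{-2}\leq-c\mu r^{-7/5}+C\mu^2r^{-8/5}.
\]
Since $r>\mu^{-1/10}$, this is false for small $\epsilon$. The claim follows.
\end{proof}

\subsection{Nonlinear stability}

\begin{proof}[Proof of Proposition~\ref{p:boot}]
It remains to turn the modulus of continuity into a gradient bound. Let $\tau=T$ if $T\leq4\mu^{-1/2}$, and $\tau=\mu^{-1/2}$ otherwise. Set $t_0=T-\tau$. Fix $y_*$ and set $y_1=y_*-\bar v\tau$. Split $\phi-\phi(t_0,y_1)=\phi_1+\phi_2$, with $\phi_1$ supported in $\{t>t_0\}$ and $\phi_2$ in $\{t\leq t_0\}$. Then
\[
|\phi_2(t,y)|\leq C\mu\big(\sqrt{1+\tau}+|y-y_1|\big)(1+t_0-t)^2.
\]
If $t_0=0$, this is \eqref{init}. Otherwise it follows from Lemma~\ref{l:mod} at time $t_0$ and from \eqref{boot}, since $\Gamma\leq\sqrt\tau$. With $p=0$, we deduce for $t\geq t_0$ and $l=0,1$ that
\begin{equation}\label{S1}
|\nabla^lK*\phi_2|\leq C\mu\,e^{-c(t-t_0)}\big(\sqrt{1+\tau}+|y-y_1|\big).
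\end{equation}

By \eqref{boot}, $|\nabla\phi(t)|\leq C\Gamma\mu\sqrt{1+T-t}$. For $t\in[t_0,T]$, the integral in \eqref{ren} is therefore at most $C\Gamma^2\mu^2(1+\tau)$. As $\tau\leq4\mu^{-1/2}$, this is at most $\mu(1+\tau)^{-1/2}$ for small $\epsilon$. We also have $\epsilon\leq\mu\sqrt{(1+\tau)(1+t_0)}$. Hence, on $[t_0,T]$,
\begin{equation}\label{S2}
|\nabla^l(\phi-K*\phi)|\leq C\mu\Big((1+\tau)^{-1/2}+\sqrt{1+\tau}\,e^{-c(t-t_0)}\Big).
\end{equation}
By causality, $\phi_1-K*\phi_1=\mathbf 1_{t>t_0}(\phi-K*\phi+K*\phi_2)$, and
\[
\nabla\phi=\nabla(\phi-K*\phi)+\nabla K*\phi_2+\sum_{j\geq1}\nabla K^{*j}*(\phi_1-K*\phi_1).
\]
At $(T,y_*)$, the first two terms are $\mathcal O(\mu)$, by \eqref{S1} and \eqref{S2}. For the sum, we use these bounds, \eqref{green}, and $|y-y_1|\leq|y_*-y-\bar v(T-t)|+C(t-t_0)$. We find that it is at most
\[
C\mu\int_0^\tau\frac{(1+\tau)^{-1/2}+(\sqrt{1+\tau}+t')\,e^{-ct'}}{\sqrt{1+\tau-t'}}\,\md t'\leq C\mu.\qedhere
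\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider first data as in (F2). Assume that $\cN\leq\Gamma\mu(\cdot)$ on $[0,T]$. We apply Proposition~\ref{p:boot} at every time $t\leq T$, then Proposition~\ref{p:damp}. Since $\mu(t)\leq\mu(T)\sqrt{1+T-t}$, we get $\cN(T)\leq C'\mu(T)$, with $C'$ independent of $\Gamma$. By \eqref{normal} we may also assume that $\cN(0)\leq C'\mu(0)$.

Choose $\Gamma=2C'$, and then $\epsilon_0$ small. By continuity, $\cN\leq C'\mu(\cdot)$ as long as the solution exists. By (F2), the solution is global. Together with \eqref{slope}, this gives \eqref{main}.

For general data, use Lemma~\ref{l:data}. The bounds on $\cN_0$ make the approximate solutions $V^j$ relatively compact in $\mathscr C^1$, locally on each side and up to the boundary. By \eqref{slope}, the fronts are locally relatively compact in $\mathscr C^2$. Any limit solves \eqref{syst} with the given data and satisfies \eqref{main}.
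\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The limit $\ell$ exists by subadditivity, and the upper bound follows from \eqref{main}. For fixed $t$, the function $\psi(t)-\psi_0$ is bounded. Thus $\ell\leq\|\nabla\psi(t)\|_{L^\infty}\leq C\|V(t)\|_{L^\infty}$, by \eqref{slope}.
\end{proof}

\subsection{Exponential stability on cylinders}\label{s:cyl}

\begin{proof}[Proof of Theorem~\ref{th:cyl}]
The results of Section~\ref{s:facts}, Proposition~\ref{p:hf} and Lemma~\ref{l:data} hold for $y\in\mathbb T^{d-1}$, with the same proofs. No pinning is needed here, provided that we change unknowns. Let $\bar w$ be the mean of $w$ in $y$. The operator $\cL_0[a]$ acts only on $(W,w-\bar w,\partial_t\bar w)$, which we take as unknowns. Accordingly, we drop $w$, but not $\nabla w$, from the norm $\sn{\cdot}$. Weights and cut-offs, which now depend only on $(t,x)$, multiply these new unknowns. The resulting commutators are controlled by Poincar\'e's inequality.

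In these unknowns, the determinant of the constant-coefficient problem is $\Delta(\lambda,\eta)$ for $\eta\neq0$, and $\Delta(\lambda,0)/\lambda$ for $\eta=0$. By assumption, it does not vanish for $\Re\lambda>-\alpha_0$. Fix $\alpha<\alpha'<\alpha_0$. The proof of Proposition~\ref{p:lin} now applies with $\delta=0$ and $\gamma\in[-\alpha',\gamma_0]$. It gives estimate (2) for $\cL_0[a]$ and all $T$, with the weights $e^{\alpha't}$ and $e^{\alpha't-\kappa|x-x_*|}$.

Use the first weight if $\mathcal X=H^s$ and the second one if $\mathcal X=H^s_\ul$, and define $\cN$ with the corresponding norms. The product estimates of Proposition~\ref{p:damp} hold in both cases, since every interior term contains a factor $V$ or a derivative of $V$. As there is no pinning term, \eqref{damp0} becomes
\[
\cN(T)\leq C\|V_0\|_{\mathcal X}\,e^{-\alpha'T}+C\sup_{0\leq t\leq T}e^{-\alpha(T-t)}\cN(t)^2.
\]
A continuity argument gives global existence and $\cN(t)\leq C\|V_0\|_{\mathcal X}e^{-\alpha t}$. We pass to general data as above. Finally, \eqref{slope} gives the decay of $\nabla\psi$ and $\nabla^2\psi$, and the convergence of $\psi$ to a constant follows by integration.
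\end{proof}

\appendix

\section{An example}\label{s:example}

Notation is local to this appendix. Consider the barotropic Euler equations for density and momentum $U=(\rho,\rho\mathbf u)$, with pressure $p(\rho)$ and sound speed $c=\sqrt{p'}>0$. Take a stationary shock with velocities $(u_\pm,0)$ such that
\[
u_->c_-,\qquad0<u_+<c_+,\qquad u_+u_-<c_+^2+u_+^2.
\]
The last inequality is Majda's condition \cite{Ma1}. It holds for all shocks of an isothermal gas, for which $u_+u_-=c^2$. Add any smooth source such that $g(U)=-(U-\bU_\pm)$ near $\bU_\pm$. Then (H1) holds, and (S1) holds with $\alpha_0=1$.

We have $\E_-=\{0\}$. Write $(u,c)=(u_+,c_+)$ and $z=\lambda+1$. Downstream, the only unstable spatial eigenvalue is
\[
\omega=\frac{uz+c\sqrt{z^2+(c^2-u^2)|\eta|^2}}{c^2-u^2},
\]
where the square root has positive real part. It solves $(z+u\omega)^2=c^2(\omega^2-|\eta|^2)$. The row vector $(z+2u\omega,-\omega,-\mbi\eta)$ is a left null vector of $z+\omega\A_+ +\mbi\F_+(\eta)$, hence it annihilates $\A_+\E_+$.

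The jump conditions give $[\bU]_0=([\rho]_0,0,0)$, $[F_j(\bU)]_0=(0,0,[p]_0e_j)$ and $[p]_0=u_+u_-[\rho]_0$. Up to a nonvanishing factor,
\[
\Delta(\lambda,\eta)=\lambda\,b(\lambda+1,\eta)+u_+u_-|\eta|^2,\qquad
b(z,\eta)=\frac{(c^2+u^2)z+2uc\sqrt{z^2+(c^2-u^2)|\eta|^2}}{c^2-u^2}.
\]
Since $\Re b>0$ when $\Re z>0$, every zero other than the origin has $\Re\lambda<0$. This is (S2). Moreover,
\[
\lambda_*(\eta)=-u_+u_-\frac{c-u}{c+u}|\eta|^2+\mathcal O(|\eta|^4),
\]
so that (S3) holds.

For (H2), the determinant is $\lambda b(\lambda,\eta)+u_+u_-|\eta|^2$. It does not vanish when $\Re\lambda\geq0$, $(\lambda,\eta)\neq0$ and $\Re b>0$. The remaining case is $\lambda=\mbi\tau$ with $\tau^2\geq(c^2-u^2)|\eta|^2$. There $\lambda b$ is negative and at most $-(c^2+u^2)|\eta|^2$, so that the determinant is negative. Theorem~\ref{th:main} therefore applies in every dimension $d\geq2$.

\end{document}
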